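\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Hg}{\mathfrak{H}_g}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
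\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\vol}{\operatorname{vol}}

\title[Equidistribution of Galois orbits for almost all CM fields]{Equidistribution of Galois Orbits of CM Abelian Varieties for Almost All CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove the equidistribution conjecture for Galois orbits of CM points on the Siegel modular variety $\Ag$ for almost all CM fields of degree $2g$, ordered by height. The result holds in every dimension $g\ge2$, applies to all principally polarized abelian varieties with multiplication by the maximal order, and has a power-saving error term. It requires neither a hypothesis on $L$-functions nor a fixed split prime.
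\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A principally polarized abelian variety $A$ of dimension $g$ with complex multiplication is defined over $\overline\Q$. Its conjugates under $\Gal(\overline\Q/\Q)$ form a finite subset of the moduli space $\Ag=\Sp_{2g}(\Z)\backslash\Hg$. Let $\nu_A$ be the uniform probability measure on this subset, and let $\mu$ be the probability measure on $\Ag$ that comes from the invariant measure on the Siegel space $\Hg$. The \emph{equidistribution conjecture} predicts that
\[
\nu_{A_i}\longrightarrow\mu
\]
for every sequence of CM points $A_i$ having only finitely many terms in each proper special subvariety (cf.~\cite{Zhang2005}). It strengthens the Andr\'e--Oort conjecture for $\Ag$, which asserts that such a sequence is Zariski dense and which was proved by Tsimerman~\cite{Tsimerman2018}.

Let us review the known cases. For $g=1$, the conjecture is a theorem of Duke~\cite{Duke1988}. Cohen~\cite{Cohen2005}, Clozel--Ullmo~\cite{ClozelUllmo2005}, Zhang~\cite{Zhang2005}, and Venkatesh~\cite{Venkatesh2010} obtained analogues for Hilbert modular varieties and quaternionic Shimura varieties. Khayutin~\cite{Khayutin2019} treated products of modular curves, assuming two fixed split primes and the absence of exceptional zeros. In these results the maximal totally real subfield of the CM field is fixed. For $g\ge2$, however, the points of $\Ag$ with multiplication by the maximal order of a fixed totally real field of degree $g$ lie on finitely many Hilbert modular varieties. To obtain the limit $\mu$ with maximal orders, the totally real field has to vary.

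When the field varies in this way, the closest results concern torus orbits on spaces of lattices. Einsiedler--Lindenstrauss--Michel--Venkatesh~\cite{ELMV2011} proved the analogue of Duke's theorem for cubic fields by combining measure rigidity with a subconvexity bound. Lemke Oliver--Thorner--Zaman~\cite{LOTZ2024} supplied the required bound for almost all totally real fields in suitable families of prime degree. Dang--Li~\cite{DangLi2023} proved that periodic tori equidistribute on average. As far as we know, no analogous statement has been proved for individual Galois orbits in $\Ag$ with $g$ arbitrary.

In this paper, we prove the conjecture for almost all CM fields, with a rate of convergence. Define the \emph{height} of a CM field $K$ by
\[
H(K):=\min\Bigl\{\max_{\sigma\colon K\to\C}|\sigma(\alpha)|\ \Bigm|\ \alpha\in\cO_K,\ \bar\alpha=-\alpha,\ K=\Q(\alpha)\Bigr\}.
\]
Let $\cK(X)$ be the finite set of isomorphism classes of CM fields of degree $2g$ and height at most $X$. For a function $\varphi\colon\Ag\to\R$, let $\|\varphi\|$ be the sum of its supremum norm and its Lipschitz constant with respect to a fixed invariant metric on $\Hg$. For a probability measure $\nu$ on $\Ag$, put
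\[
D(\nu):=\sup_{\|\varphi\|\le1}\Bigl|\int\varphi\,d\nu-\int\varphi\,d\mu\Bigr|.
\]
Then $\nu_i\to\mu$ weakly if and only if $D(\nu_i)\to0$.

\begin{theorem}[see \S\ref{sec:completion}]
\label{thm:main}
For every $g\ge2$, there exists $\delta>0$ with the following property. For all but $O(X^{-\delta}|\cK(X)|)$ of the fields $K\in\cK(X)$, every principally polarized abelian variety $A$ of dimension $g$ with complex multiplication by $\cO_K$ satisfies
\[
D(\nu_A)\le X^{-\delta}.
\]
\end{theorem}

The conclusion holds simultaneously for all CM types, all principal polarizations, and all Galois orbits attached to $K$. Theorem~\ref{thm:polynomials} gives a version that allows certain nonmaximal orders. We do not prove the full conjecture: our argument bounds the number of exceptional fields, but it does not decide whether a given field is exceptional. The exponent $\delta$ that it produces is small.

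The proof counts abelian varieties together with an endomorphism that is anti-invariant under the Rosati involution. Such pairs correspond to conjugacy classes of lattice points in the Lie algebra of $\Sp_{2g}$. By the main theorem of complex multiplication, each Galois orbit is stable under certain isogenies attached to split primes. In the family of all lattice points, the kernels of these isogenies behave like independent random Lagrangian subspaces. The spectral gap of the Hecke operators therefore bounds the variance of the orbit averages (Proposition~\ref{prop:moment}). The saving is a power of $X$, and for most fields every Galois orbit is so large that a single badly distributed orbit is visible in the variance.

Deducing the behavior of most members of a family from an average and an invariance property is the mechanism of quantum ergodicity (cf.~\cite{Zelditch1987}). The combination of invariance, the Cauchy--Schwarz inequality, and a spectral gap also appears in Venkatesh's work~\cite{Venkatesh2010}. We count lattice points by Bhargava's method of averaging over a fundamental domain~\cite{Bhargava2005}, and we control discriminants by a theorem of Bhargava--Shankar--Wang~\cite{BSW2022}.

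\subsection*{Notation}
Throughout, $g\ge2$ is fixed, and
\[
n:=g(g+1),\qquad d:=g(2g+1)=n+g^2.
\]
The parameter $X$ is assumed to be sufficiently large. Implied constants depend only on $g$ and, where these occur, on the exponents $\varepsilon$ and $\eta$. We regard $\overline\Q$ as a subfield of $\C$. The ring of integers, the ideal class group, and the absolute value of the discriminant of a number field $K$ are denoted by $\cO_K$, $\Cl(K)$, and $D_K$. The maximal totally real subfield of a CM field $K$ is denoted by $K^+$.

\section{Symplectic lattices}
\label{sec:symplectic}

Let $V:=\Z^{2g}$, with basis $e_1,\ldots,e_{2g}$ and the standard symplectic form $\psi$, so that $\psi(e_i,e_{g+i})=1$. Put $G:=\Sp_{2g}(\R)$ and $\Gamma:=\Sp_{2g}(\Z)$. We realize the Siegel space as
\[
\Hg=\{z\in G\mid z^2=-1,\ \psi(v,zv)>0\text{ for all }0\ne v\in\R^{2g}\},
\]
on which $G$ acts by $\gamma\cdot z=\gamma z\gamma^{-1}$. It has real dimension $n$. The point $z$ corresponds to the torus $\R^{2g}/V$ with the complex structure $z$ and the principal polarization $\psi$. We write $\mu$ also for the invariant measure on $\Hg$ that gives a fundamental domain of $\Gamma$ the volume $1$.

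Let $o\in\Hg$ be the point for which $\psi(v,ow)$ is the standard inner product. The Lie algebra $\fg$ of $G$ has dimension $d$. It is the direct sum of its subspaces $\mathfrak u$ and $\mathfrak s$ of skew-symmetric and symmetric matrices, which have dimensions $g^2$ and $n$. Put $\fg_\Z:=\fg\cap\operatorname{M}_{2g}(\Z)$, and let $|\cdot|$ be the Frobenius norm on $\fg$.

\subsection{Elliptic elements}

\begin{definition}
An element $T\in\fg$ is \emph{elliptic} if its characteristic polynomial $f_T$ has $2g$ distinct purely imaginary roots. For $z=\gamma\cdot o\in\Hg$ and $0<r\le1$, put
\[
C(z,r):=\gamma\,\{u+v\mid u\in\mathfrak u,\ v\in\mathfrak s,\ |u|\le c_0X,\ |v|\le c_0rX\}\,\gamma^{-1},
\]
where $c_0$ is a constant fixed in Lemma~\ref{lem:elliptic}.
\end{definition}

The set $C(z,r)$ is convex and does not depend on the choice of $\gamma$. Conjugation preserves volumes in $\fg$, so $\vol C(z,r)\asymp r^nX^d$, uniformly in $z$.

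\begin{lemma}\label{lem:elliptic}
Let $T\in\fg$ be elliptic.
\begin{enumerate}[label=(\roman*)]
\item Exactly one point $z(T)\in\Hg$ commutes with $T$.
\item Suppose that the roots of $f_T$ have absolute value at most $X$ and that $\dist(z(T),z)\le r\le1$. If $c_0$ is sufficiently large in terms of $g$, then $T\in C(z,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $f_T$ is even, so its roots are $\pm\sqrt{-1}\,\lambda_j$ with distinct $\lambda_1,\ldots,\lambda_g>0$. The space $\R^{2g}$ is the $\psi$-orthogonal sum of the planes $\ker(T^2+\lambda_j^2)$. A complex structure commuting with $T$ preserves each plane and equals $\pm T/\lambda_j$ on it. Both signs preserve $\psi$. Since $T$ has no real eigenvector, the quadratic form $\psi(v,Tv)$ is definite on each plane, and exactly one sign satisfies the positivity condition. This proves (i).

For (ii), we may assume that $z=o$. Then $z(T)=\exp(s)\cdot o$ with $s\in\mathfrak s$ and $|s|\ll r$. The element $T_0:=\exp(-s)T\exp(s)$ commutes with $o$, and hence lies in $\mathfrak u$. Being skew-symmetric, it satisfies $|T_0|\ll X$. Therefore $|T-T_0|\ll rX$.
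\end{proof}

\subsection{Isogenies and Hecke operators}

Let $p$ be an odd prime and let $\Lambda\subset V/pV$ be a Lagrangian subspace. Put
\[
V_\Lambda:=\{v\in p^{-1}V\mid pv\bmod pV\in\Lambda\}.
\]
The form $p\psi$ is integral and unimodular on $V_\Lambda$.

\begin{definition}
For $z\in\Hg$, let $z/\Lambda\in\Ag$ be the class of the torus $\R^{2g}/V_\Lambda$ with the complex structure $z$ and the polarization $p\psi$. For a function $\varphi$ on $\Ag$, let $\mathsf H_p\varphi(z)$ be the average of $\varphi(z/\Lambda)$ over all Lagrangian subspaces $\Lambda\subset V/pV$.
\end{definition}

For $\gamma\in\Gamma$, we have $(\gamma\cdot z)/\gamma\Lambda=z/\Lambda$, so $\mathsf H_p\varphi$ is a function on $\Ag$. If the columns of $m\in\GL_{2g}(\Q)$ form a symplectic basis of $(V_\Lambda,p\psi)$, then $z/\Lambda$ is the class of $m^{-1}zm$. Since $\sqrt p\,m\in G$, it follows that
\begin{equation}\label{eq:lipschitz}
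|\varphi(z/\Lambda)-\varphi(z'/\Lambda)|\le\|\varphi\|\dist(z,z')
\qquad(z,z'\in\Hg).
\end{equation}

\begin{proposition}[{cf.~\cite[Theorem~1.1]{COU2001}}]
\label{prop:gap}
There exists $\theta\in(0,1/4]$ such that
\[
\|\mathsf H_p\varphi\|_{L^2}\ll p^{-\theta}\|\varphi\|_{L^2}
\]
for every odd prime $p$ and every $\varphi\in L^2(\Ag,\mu)$ with $\int\varphi\,d\mu=0$.
\end{proposition}

\begin{proof}
The operator $\mathsf H_p$ is self-adjoint, by duality of isogenies. Its square is a convex combination of the normalized Hecke operators attached to the diagonal elements $a_k\in\Sp_{2g}(\Q)$ with $k$ entries $p$, $k$ entries $p^{-1}$, and all other entries $1$, where $0\le k\le g$. The coefficient for $k=0$ is the reciprocal of the number of Lagrangian subspaces, and is at most $1/p$. For $k\ge1$, the theorem of Clozel--Oh--Ullmo bounds the norm of the operator attached to $a_k$ on functions of mean zero by $O(p^{-c})$, where $c>0$ depends only on $g$.
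\end{proof}

\subsection{Reduction theory}

Let $B\subset G$ be the Borel subgroup that stabilizes the subspaces $W_i:=\R e_1+\cdots+\R e_i$ for $1\le i\le g$, and let $\beta_1,\ldots,\beta_g$ be the simple roots of the diagonal torus. The lattice $\fg_\Z$ has a basis consisting of $g$ diagonal matrices and one root vector for each root. An element of $\fg$ stabilizes $W_i$ if its coordinate at $-\beta$ vanishes for every positive root $\beta$ that involves $\beta_i$.

By reduction theory (see~\cite{Borel1969}), $\Gamma$ has a fundamental domain $\cD\subset\Hg$ contained in a Siegel set. Thus every $z\in\cD$ has the form $z=ua\cdot o$, where $u$ lies in a fixed compact subset of the unipotent radical of $B$, and $a$ is a positive diagonal element with $a^{\beta_i}\gg1$ for all $i$. The elements $a^{-1}ua$ stay in a compact set. In these coordinates, $\mu$ is a constant multiple of
\begin{equation}\label{eq:haar}
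\prod_{\beta>0}a^{-\beta}\,du\,d^\times a.
\end{equation}
For $R\ge2$, let $\cD_R\subset\cD$ be the subset on which $a^{\beta_i}\le R$ for all $i$. Then $\mu(\cD\setminus\cD_R)\ll1/R$. Every positive root is a sum of fewer than $2g$ simple roots, and hence
\begin{equation}\label{eq:bulk}
|T|\ll XR^{2g}\qquad(z\in\cD_R,\ T\in C(z,r)).
\end{equation}

\begin{lemma}\label{lem:cusp}
For $0<r\le1$ and $R\ge2$, we have
\[
\int_{\cD\setminus\cD_R}\#\{T\in\fg_\Z\cap C(z,r)\mid f_T\text{ is irreducible over }\Q\}\,d\mu(z)\ll\frac{X^d}{R}.
\]
\end{lemma}

\begin{proof}
Let $z=ua\cdot o\in\cD$. On $C(z,r)$, the diagonal coordinates are $O(X)$, and the coordinate at a root $\beta$ is $O(Xa^\beta)$. Hence
\begin{equation}\label{eq:box}
\#(\fg_\Z\cap C(z,r))\ll X^g\prod_{\beta>0}Xa^\beta\max(1,Xa^{-\beta})
=X^d\prod_{\beta>0}\max(1,a^\beta/X).
\end{equation}
Suppose that this set contains an element $T$ with $f_T$ irreducible. Then $T$ stabilizes none of the $W_i$. For each $i$, there is therefore a positive root $\beta$ involving $\beta_i$ such that the coordinate of $T$ at $-\beta$ is a nonzero integer. This gives $a^{\beta_i}\ll a^\beta\ll X$.

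Thus the factors on the right of~\eqref{eq:box} belonging to simple roots are $O(1)$. Each of the other factors is $O(a^\beta)$. By~\eqref{eq:haar}, the integral is
\[
\ll X^d\int\prod_{i=1}^g a^{-\beta_i}\,d^\times a,
\]
taken over the region where all $a^{\beta_i}\gg1$ and at least one of them exceeds $R$. This is $O(X^d/R)$.
\end{proof}

The next lemma reduces the estimation of $D(\nu)$ to finitely many test functions.

\begin{lemma}\label{lem:test}
There exists $b>0$, depending only on $g$, with the following property. For every $0<r\le1$, there are functions $\varphi_1,\ldots,\varphi_J$ on $\Ag$ of mean zero, with $J\ll r^{-b}$ and $\|\varphi_j\|\ll1/r$, such that every probability measure $\nu$ satisfies
\[
D(\nu)\le6r+2\sum_{j=1}^J\Bigl|\int\varphi_j\,d\nu\Bigr|.
\]
\end{lemma}

\begin{proof}
Choose $R\asymp1/r$ with $\mu(\cD\setminus\cD_R)\le r$. The set $\cD_R$ lies in a ball of radius $O(\log R)$ in $\Hg$, and such a ball has volume $R^{O(1)}$. Hence $\cD_R$ is covered by $J\ll r^{-b}$ balls of radius $r$. Let $z_1,\ldots,z_J\in\Ag$ be the images of their centers. Put $m_0:=0$ and
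\[
m_j(z):=\max_{i\le j}\ \max\bigl(0,\min(1,2-\dist(z,z_i)/r)\bigr),
\qquad
\chi_j:=m_j-m_{j-1}.
\]
The function $\chi_j$ is nonnegative, vanishes at distance at least $2r$ from $z_j$, and satisfies $\|\chi_j\|\ll1/r$. Moreover, $\sum_j\chi_j=m_J\le1$ and $\int(1-m_J)\,d\mu\le r$.

Put $\varphi_j:=\chi_j-\int\chi_j\,d\mu$ and $\Delta:=\sum_j|\int\varphi_j\,d\nu|$. Then $\int(1-m_J)\,d\nu\le r+\Delta$. If $\|\varphi\|\le1$, then
\[
\Bigl|\varphi-\sum_j\varphi(z_j)\chi_j\Bigr|\le2r+(1-m_J).
\]
Integrating against $\nu$ and against $\mu$ gives $|\int\varphi\,d\nu-\int\varphi\,d\mu|\le\Delta+(3r+\Delta)+3r$.
\end{proof}

\section{A second moment estimate}
\label{sec:moment}

For the rest of the paper, put
\[
\kappa:=\frac1{1+n+2d+2g(d-1)(n+1)},\qquad Y:=X^\kappa.
\]
Let $\cP$ be the set of primes in $(Y,2Y]$, and put $P:=|\cP|\asymp Y/\log Y$. We say that a monic integral polynomial \emph{splits at $p$} if it is a product of distinct linear factors modulo $p$.

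\begin{definition}
Let $T\in\fg_\Z$ and $p\in\cP$. If $f_T$ splits at $p$, let $\mathcal L_p(T)$ be the set of $T$-stable Lagrangian subspaces of $V/pV$. Otherwise, put $\mathcal L_p(T):=\emptyset$. For a function $\varphi$ on $\Ag$ and $z\in\Hg$, define
\[
\Psi_{\varphi,p}(z,T):=\sum_{\Lambda\in\mathcal L_p(T)}\varphi(z/\Lambda),
\qquad
\Psi_\varphi(z,T):=\sum_{p\in\cP}\Psi_{\varphi,p}(z,T).
\]
If $T$ is elliptic, put $\Psi_\varphi(T):=\Psi_\varphi(z(T),T)$.
\end{definition}

The number $\Psi_\varphi(T)$ depends only on the $\Gamma$-conjugacy class of $T$.

\begin{remark}\label{rem:lagrangians}
If $f_T$ splits at $p$, then the eigenvalues of $T$ on $V/pV$ form $g$ pairs $\pm\lambda$ with $\lambda\ne0$. Two eigenlines are orthogonal unless their eigenvalues are opposite. Hence an element of $\mathcal L_p(T)$ is obtained by choosing one eigenline from each pair, and $|\mathcal L_p(T)|=2^g$.
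\end{remark}

Let $\cT(X)$ be the set of elliptic $T\in\fg_\Z$ such that $f_T$ is irreducible over $\Q$ and its roots have absolute value at most $X$.

\begin{proposition}\label{prop:moment}
For every bounded Lipschitz function $\varphi\colon\Ag\to\R$ of mean zero, we have
\[
\sum_{T\in\Gamma\backslash\cT(X)}\Psi_\varphi(T)^2\ll P^2X^dY^{-2\theta}\|\varphi\|^2.
\]
\end{proposition}

\begin{proof}
We may assume that $\|\varphi\|=1$, and we omit $\varphi$ from the notation. Then $|\Psi_p|\le2^g$. Put $r:=1/Y$ and $R:=Y^{n+1}$, and let $S$ be the sum to be estimated.

We first replace $S$ by an integral. The centralizer of an elliptic element $T$ in $\Gamma$ fixes $z(T)$. It is therefore a finite subgroup of $\GL_{2g}(\Z)$, and has order $O(1)$. A ball of radius $r$ in $\Hg$ has volume $\gg r^n$. Unfolding the sum over the conjugates of $T$, we obtain
\[
\int_\cD\#\{T'\text{ conjugate to }T\text{ under }\Gamma\mid\dist(z(T'),z)\le r\}\,d\mu(z)\gg r^n.
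\]
Consequently,
\[
r^nS\ll\int_\cD\ \sum_{\substack{T\in\cT(X)\\ \dist(z(T),z)\le r}}\Psi(T)^2\,d\mu(z).
\]
By Lemma~\ref{lem:elliptic}, every $T$ in the inner sum lies in $C(z,r)$. On $\cD\setminus\cD_R$, we use the bound $\Psi(T)^2\ll P^2$ and Lemma~\ref{lem:cusp}. On $\cD_R$, we use the bound $\Psi(T)^2\ll\Psi(z,T)^2+P^2r^2$, which follows from~\eqref{eq:lipschitz}. Since the terms are nonnegative, we may then extend the sum to all lattice points of $C(z,r)$. This gives
\begin{equation}\label{eq:unfolded}
r^nS\ll\frac{P^2X^d}{R}+\int_{\cD_R}\ \sum_{T\in\fg_\Z\cap C(z,r)}\bigl(\Psi(z,T)^2+P^2r^2\bigr)\,d\mu(z).
\end{equation}

Next, fix $z\in\cD_R$. Since $C(z,r)$ is convex and satisfies~\eqref{eq:bulk}, each coset of $m\fg_\Z$ in $\fg_\Z$ has
\begin{equation}\label{eq:count}
m^{-d}\vol C(z,r)+O(\mathcal E),\qquad\mathcal E:=(XR^{2g})^{d-1},
\end{equation}
points in $C(z,r)$, uniformly in $m\ge1$. By the choice of $\kappa$,
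\begin{equation}\label{eq:error}
Y^{2d}\mathcal E=r^nX^dY^{-1}.
\end{equation}
In particular, $C(z,r)$ contains $O(r^nX^d)$ lattice points. Expand $\Psi^2=\sum_{p,q}\Psi_p\Psi_q$. The terms with $p=q$, together with the term $P^2r^2$, contribute $O((P+P^2r^2)r^nX^d)$ to~\eqref{eq:unfolded}.

Now let $p\ne q$. The number $\Psi_p(z,T)$ depends only on $z$ and on $T$ modulo $p$. The group $\Gamma$ acts transitively on the Lagrangian subspaces of $V/pV$. Hence the proportion of $T\in\fg_\Z/p\fg_\Z$ with $\Lambda\in\mathcal L_p(T)$ does not depend on $\Lambda$. The mean of $\Psi_p(z,T)$ over $T$ modulo $p$ is therefore $c_p\mathsf H_p\varphi(z)$, where $0\le c_p\le2^g$. By the Chinese remainder theorem and~\eqref{eq:count} with $m=pq$,
\[
\sum_{T\in\fg_\Z\cap C(z,r)}\Psi_p(z,T)\Psi_q(z,T)
=c_pc_q\vol C(z,r)\,\mathsf H_p\varphi(z)\,\mathsf H_q\varphi(z)+O(Y^{2d}\mathcal E).
\]
By the Cauchy--Schwarz inequality, Proposition~\ref{prop:gap}, and~\eqref{eq:error}, the integral of this expression over $\cD_R$ is $O(r^nX^dY^{-2\theta})$.

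Substituting these estimates into~\eqref{eq:unfolded} and using $1/R=r^n/Y$, we conclude that
\[
S\ll P^2X^d\bigl(Y^{-1}+P^{-1}+Y^{-2}+Y^{-2\theta}\bigr).
\]
Since $\theta\le1/4$, the last term dominates.
\end{proof}

\section{CM fields of bounded height}
\label{sec:fields}

\begin{definition}
Let $\cF(X)$ be the set of polynomials
\[
f(x)=h(x^2),\qquad h(y)=y^g+a_1y^{g-1}+\cdots+a_g\in\Z[y],
\]
that have $2g$ distinct purely imaginary roots, all of absolute value at most $X$. We call $f\in\cF(X)$ \emph{generic} if it is irreducible and, for every root $\alpha$, its Galois group contains the transposition that exchanges $\alpha$ and $-\alpha$.
\end{definition}

The set $\cF(X)$ lies in the box $\mathcal B(X)$ of integral points with $|a_i|\le\binom gi X^{2i}$, which has $O(X^n)$ elements. The defining conditions hold whenever $(a_i/X^{2i})_i$ belongs to a certain nonempty open set, and hence $|\cF(X)|\asymp X^n$.

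If $f\in\cF(X)$ is irreducible, then $K_f:=\Q[x]/(f)$ is a CM field with $K_f^+\cong\Q[y]/(h)$. The fields obtained in this way are exactly the members of $\cK(X)$.

\subsection{Split primes}

Let $s(f)$ be the number of $p\in\cP$ at which $f$ splits. The following is a standard sieve argument (cf.~\cite{Gallagher1973}).

\begin{proposition}\label{prop:split}
There exists $c_1>0$ such that all but $O(X^n/P)$ of the polynomials $f\in\cF(X)$ are generic and satisfy $s(f)\ge c_1P$.
\end{proposition}

\begin{proof}
Consider the following three conditions on $f$ modulo $p$.
\begin{enumerate}[label=(\roman*)]
\item It is a product of distinct linear factors.
\item It is the product of one irreducible quadratic factor and distinct linear factors.
\item It is irreducible.
\end{enumerate}
Condition (i) holds if the roots of $h$ are distinct nonzero squares in $\F_p$. Condition (ii) holds if they are $g-1$ distinct nonzero squares and one nonsquare. Condition (iii) holds if $h$ is the minimal polynomial of a nonsquare of $\F_{p^g}$ that generates this field. Thus there exists $c_1>0$ such that each condition holds for at least $2c_1p^g$ residue classes of $(a_1,\ldots,a_g)$ when $p$ is large.

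Fix one of the conditions. Let $\xi_p$ be its indicator function, and let $\rho_p\ge2c_1$ be its density modulo $p$. Each side of $\mathcal B(X)$ has length at least $X^2$. For distinct $p,q\in\cP$, the mean of $(\xi_p-\rho_p)(\xi_q-\rho_q)$ over $\mathcal B(X)$ is therefore $O(Y^2/X^2)$. Hence the mean of $(\sum_{p\in\cP}(\xi_p-\rho_p))^2$ is $O(P)$. By Chebyshev's inequality, the condition holds for at least $c_1P$ primes in $\cP$, apart from $O(X^n/P)$ exceptional polynomials.

Suppose that $f$ is not exceptional for any of the three conditions. By (i), $s(f)\ge c_1P$. By (iii), $f$ is irreducible. By (ii), its Galois group contains a transposition. The Galois group commutes with negation, so this transposition exchanges a pair $\pm\alpha$. Since the group is transitive, it contains all such transpositions.
\end{proof}

\subsection{Discriminants}

We use the following consequence of the uniformity estimates of Bhargava--Shankar--Wang.

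\begin{proposition}[{\cite[Theorems~1.5 and~4.4]{BSW2022}}]
\label{prop:BSW}
There exists $c_2>0$, depending only on $g$, with the following property. Let $H,W\ge1$. The number of monic integral polynomials $y^g+a_1y^{g-1}+\cdots+a_g$ with $|a_i|\le H^i$ whose discriminant is divisible by $m^2$ for some squarefree $m>W$ is
\[
\ll H^{g(g+1)/2+\varepsilon}\bigl(W^{-1/2}+H^{-c_2}\bigr).
\]
\end{proposition}

\begin{proposition}\label{prop:discriminant}
For every $0<\eta<1$, there exists $c(\eta)>0$ such that all but $O(X^{n-c(\eta)})$ of the irreducible polynomials $f\in\cF(X)$ satisfy
\begin{equation}\label{eq:large}
D_{K_f}/D_{K_f^+}\ge X^{2g^2-\eta}.
\end{equation}
\end{proposition}

\begin{proof}
For a nonzero integer $k$, let $k^\flat$ be the product of the primes that divide $k$ exactly once. Write $K=K_f$, and let $\mathfrak d$ be the relative discriminant of $K/K^+$. Then $D_K/D_{K^+}=D_{K^+}\Nm\mathfrak d$. Since $\disc(h)/D_{K^+}$ is the square of an integer, we have $D_{K^+}\ge\disc(h)^\flat$. Moreover, $K=K^+(\sqrt y)$ for a root $y$ of $h$, whose norm is $\pm a_g$. If $p$ divides $a_g$ exactly once, then $y$ has valuation $1$ at some prime above $p$, and this prime ramifies in $K$. Hence
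\[
D_K/D_{K^+}\ge\disc(h)^\flat\,a_g^\flat.
\]
Put $Z:=X^{\eta/3}$. It suffices to show that each of the following conditions holds for only $O(X^{n-c})$ polynomials, for some $c>0$:
\begin{enumerate}[label=(\roman*)]
\item $a_g^\flat<X^{2g}/Z$;
\item $|\disc(h)|<X^{2g(g-1)}/Z$;
\item $u:=|\disc(h)|/\disc(h)^\flat>Z$.
\end{enumerate}

For (i), note that $1\le a_g\le X^{2g}$ and that $a_g/a_g^\flat$ is a powerful number. There are $O(\sqrt t)$ powerful numbers up to $t$. Thus the number of possible values of $a_g$ is
\[
\ll\sum_{k<X^{2g}/Z}\sqrt{X^{2g}/k}\ll X^{2g}Z^{-1/2}.
\]

For fixed $a_1,\ldots,a_{g-1}$, the discriminant of $h$ is a polynomial in $a_g$ of degree $g-1$ with leading coefficient $\pm g^g$. If (ii) holds, then $a_g$ lies within distance $X^{2g}Z^{-1/(g-1)}$ of one of its complex roots. This settles (ii). The same reasoning with $p$-adic roots shows that, for every $k\ge1$, the congruence $\disc(h)\equiv0\pmod k$ holds for a proportion
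\begin{equation}\label{eq:roots}
\ll k^{-1/(g-1)+\varepsilon}
\end{equation}
of the residue classes of $a_g$ modulo $k$.

Finally, suppose that (iii) holds. Put $W:=Z^{1/(2g)}$, and let $m$ be the product of the prime divisors of $u$. Then $m^2$ divides $\disc(h)$. The case $m>W$ is covered by Proposition~\ref{prop:BSW} with $H\asymp X^2$. If $m\le W$, then $u$ has a divisor $k$ with $Z<k\le ZW$ whose radical is at most $W$. There are $O(X^\varepsilon)$ integers up to $X$ with a given radical, and hence $O(WX^\varepsilon)$ possible values of $k$. Since $k\le X$, the bound~\eqref{eq:roots} shows that this case contributes $O(X^{n+2\varepsilon}WZ^{-1/(g-1)})$ polynomials. For small $\varepsilon$, this is a saving of a power of $X$.
\end{proof}

\begin{corollary}\label{cor:number}
For every $0<\eta<1$, we have $|\cK(X)|\gg X^{n-\eta}$.
\end{corollary}

\begin{proof}
By Propositions~\ref{prop:split} and~\ref{prop:discriminant}, there are $\gg X^n$ irreducible $f\in\cF(X)$ satisfying~\eqref{eq:large}. Let $f$ be one of them, put $K=K_f$, and consider the lattice
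\[
\cO_K^-:=\{\alpha\in\cO_K\mid\bar\alpha=-\alpha\}
\]
of rank $g$ in the Minkowski space of $K$. The orthogonal sum $\cO_{K^+}\oplus\cO_K^-$ lies between $2\cO_K$ and $\cO_K$. Hence the covolume of $\cO_K^-$ is $\asymp(D_K/D_{K^+})^{1/2}\ge X^{g^2-\eta/2}$.

If $\alpha\in K$ is a root of $f$, then $\alpha,\alpha^3,\ldots,\alpha^{2g-1}$ are linearly independent elements of $\cO_K^-$. The successive minima therefore satisfy $\lambda_i\ll X^{2i-1}$. Their product is $\gg X^{g^2-\eta/2}$, and $\sum_i(2i-1)=g^2$. It follows that $\lambda_i\gg X^{2i-1-\eta/2}$ for every $i$. Thus the elements of $\cO_K^-$ whose conjugates are bounded by $X$ lie on a line, and there are $O(X^{\eta/2})$ of them. Hence $K$ arises from $O(X^{\eta/2})$ members of $\cF(X)$.
\end{proof}

\section{The Galois orbits}
\label{sec:orbits}

In this section, let $f\in\cF(X)$ be generic. Put $K:=K_f$, and let $M\subset\C$ be the splitting field of $f$. The group $\Gal(M/\Q)$ contains, for each embedding $\phi\colon K\to M$, an element that exchanges $\phi$ and $\bar\phi$ and fixes all other embeddings. Consequently, it acts transitively on the $2^g$ CM types of $K$. It also follows that $K$ has no proper CM subfield. Indeed, two distinct embeddings $\phi,\phi'$ would agree on such a subfield, with $\phi'\ne\bar\phi$, and then $\bar\phi$ would agree with $\phi'$ on it as well.

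\begin{definition}
An \emph{$f$-triple} is an isomorphism class of triples $(A,\lambda,\alpha)$, where $(A,\lambda)$ is a principally polarized abelian variety of dimension $g$ over $\C$, and $\alpha\in\End(A)$ satisfies $f(\alpha)=0$.
\end{definition}

For an $f$-triple, $A$ has complex multiplication by $K$ with a primitive CM type. Thus $A$ is simple, $\End(A)\otimes\Q=K$, and the Rosati involution is complex conjugation. The triple is defined over $\overline\Q$, so $\Gal(\overline\Q/\Q)$ acts on the set of $f$-triples with finite orbits.

In a symplectic basis of $H_1(A,\Z)$, the endomorphism $\alpha$ becomes an element $T\in\cT(X)$ with $f_T=f$. By Lemma~\ref{lem:elliptic}(i), the complex structure of $A$ is $z(T)$. Hence the triple is determined by the $\Gamma$-conjugacy class of $T$, and we regard the $f$-triples as elements of $\Gamma\backslash\cT(X)$.

\subsection{The main theorem of complex multiplication}

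Every $f$-triple has a \emph{type} $(\Phi,\mathfrak b,\zeta)$. Here $\Phi$ is a CM type, $\mathfrak b\subset K$ is a lattice with $A(\C)=\C^\Phi/\Phi(\mathfrak b)$, and the polarization is given by the form $\Tr_{K/\Q}(\zeta v\bar w)$. Let $E\subset M$ be the reflex field, and let $\Nm_\Phi$ be the reflex norm, viewed as a map from the id\`eles of $E$ to those of $K$. The main theorem of complex multiplication~\cite[Theorem~18.6]{Shimura1998} states the following. If $\sigma\in\Gal(\overline\Q/E)$ acts on $E^{\mathrm{ab}}$ as the Artin symbol of an id\`ele $s$, then the conjugate of the triple by $\sigma$ has type
\[
\bigl(\Phi,\ \Nm_\Phi(s)^{-1}\mathfrak b,\ \Nm(s\cO_E)\,\zeta\bigr).
\]
For an id\`ele $s'$ of $M$, one has
\begin{equation}\label{eq:reflex}
\Nm_\Phi(\Nm_{M/E}s')=\prod_{\phi\in\Phi}\phi^{-1}\bigl(\Nm_{M/\phi(K)}s'\bigr);
\end{equation}
see~\cite[\S1]{MilneCM}.

\begin{lemma}\label{lem:CM}
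Let $p$ split completely in $M$, and let $\mathfrak a\subset\cO_K$ be an ideal with $\mathfrak a\bar{\mathfrak a}=p\cO_K$. Then every $f$-triple of type $(\Phi,\mathfrak b,\zeta)$ has a Galois conjugate of type $(\Phi,t^{-1}\mathfrak b,p\zeta)$, where $t$ is an id\`ele of $K$ that equals $1$ away from $p$ and generates $\mathfrak a$.
\end{lemma}

\begin{proof}
Let $\mathfrak P$ be a prime of $M$ above $p$. The map $\phi\mapsto\phi^{-1}(\mathfrak P)$ is a bijection from the embeddings $K\to M$ to the primes of $K$ above $p$, and it commutes with complex conjugation. Thus $\mathfrak a=\prod_{\phi\in\Phi'}\phi^{-1}(\mathfrak P)$ for some CM type $\Phi'$. Choose $\tau\in\Gal(M/\Q)$ with $\Phi'=\tau\Phi$. After replacing $\mathfrak P$ by $\tau^{-1}\mathfrak P$, we have $\Phi'=\Phi$.

Let $s'$ be a uniformizer at $\mathfrak P$, regarded as an id\`ele of $M$, and put $s:=\Nm_{M/E}s'$. Then $\Nm(s\cO_E)=p$, and $t:=\Nm_\Phi(s)$ has the required properties by~\eqref{eq:reflex}.
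\end{proof}

\subsection{Invariance under isogenies}

\begin{proposition}\label{prop:invariance}
Let $O$ be the Galois orbit of an $f$-triple $(A,\lambda,\alpha)$. For every function $\varphi\colon\Ag\to\R$, we have
\[
\frac1{|O|}\sum_{T\in O}\Psi_\varphi(T)=2^gs(f)\int\varphi\,d\nu_A.
\]
\end{proposition}

\begin{proof}
Let $p\in\cP$ be a prime at which $f$ splits. Then $p$ splits completely in $M$, and the order $\Z[x]/(f)$ is maximal at $p$. For $T\in O$, the eigenlines of $T$ on $V/pV$ are the kernels of the primes of $K$ above $p$. By Remark~\ref{rem:lagrangians}, the elements of $\mathcal L_p(T)$ are the kernels $\Lambda_{\mathfrak a}(T)$ of the $2^g$ ideals $\mathfrak a$ with $\mathfrak a\bar{\mathfrak a}=p\cO_K$.

The quotient $z(T)/\Lambda_{\mathfrak a}(T)$, with the endomorphism induced by $T$, is again an $f$-triple, which we denote by $\mathfrak a*T$. If $T$ has type $(\Phi,\mathfrak b,\zeta)$, then $\mathfrak a*T$ has type $(\Phi,t^{-1}\mathfrak b,p\zeta)$, with $t$ as in Lemma~\ref{lem:CM}. Hence $\mathfrak a*T\in O$. Since $\bar{\mathfrak a}*(\mathfrak a*T)=T$, the map $T\mapsto\mathfrak a*T$ is a permutation of $O$. Therefore
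\[
\sum_{T\in O}\Psi_{\varphi,p}(z(T),T)=2^g\sum_{T\in O}\varphi(z(T)).
\]
The map from $O$ to the Galois orbit of $(A,\lambda)$ is equivariant, so its fibers all have the same size. The right-hand side is thus $2^g|O|\int\varphi\,d\nu_A$. Summing over $p$ proves the assertion.
\end{proof}

\subsection{The size of an orbit}

Lower bounds for Galois orbits in terms of class groups go back to the theory of complex multiplication; see~\cite{Tsimerman2012} for general results. We need the sharp exponent, which is easy to obtain for generic $f$.

\begin{proposition}\label{prop:size}
Every Galois orbit $O$ of $f$-triples satisfies
\[
|O|\gg X^{-\varepsilon}(D_K/D_{K^+})^{1/2}.
\]
\end{proposition}

\begin{proof}
The class of $\cO_K\mathfrak b$ in $\Cl(K)$ is an invariant of a triple of type $(\Phi,\mathfrak b,\zeta)$. By Lemma~\ref{lem:CM}, the set of classes that occur in $O$ is stable under multiplication by $[\mathfrak a]^{-1}$ for every ideal $\mathfrak a$ as in that lemma. Since $\Cl(K)$ is finite, it is stable under the subgroup generated by these classes. If two such ideals differ in exactly one prime factor $\mathfrak p$, then their quotient is $\mathfrak p\bar{\mathfrak p}^{-1}$. Hence
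\[
|O|\ge\#\{c\,\bar c^{-1}\mid c\in\mathcal C\},
\]
where $\mathcal C\subset\Cl(K)$ is generated by the primes lying above rational primes that split completely in $M$.

Fix an embedding $K\subset M$. Every ideal class of $M$ contains an unramified prime of degree one, so $\mathcal C$ contains $\Nm_{M/K}\Cl(M)$. By class field theory, $[\Cl(K):\mathcal C]\le[M:K]\ll1$. The kernel of $c\mapsto c\,\bar c^{-1}$ is the group of ambiguous classes. By Chevalley's formula (see~\cite[Chapter~13, \S4]{Lang1990}), its order is at most $2^{t+g}|\Cl(K^+)|$, where $t$ is the number of finite primes of $K^+$ that ramify in $K$. Since $2^t\ll D_K^\varepsilon$, we obtain
\[
|O|\gg D_K^{-\varepsilon}\,\frac{|\Cl(K)|}{|\Cl(K^+)|}.
\]
For fields of fixed degree, the Brauer--Siegel theorem~\cite{Brauer1947} states that the product of the class number and the regulator lies between constant multiples of $D^{1/2-\varepsilon}$ and $D^{1/2+\varepsilon}$, where $D$ is the absolute discriminant. The regulator of $K$ is at most $2^{g-1}$ times that of $K^+$. Hence $|O|\gg D_K^{-3\varepsilon}(D_K/D_{K^+})^{1/2}$. Finally, $D_K\le|\disc(f)|\ll X^{2g(2g-1)}$, and $\varepsilon$ is arbitrary.
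\end{proof}

\section{\texorpdfstring{Proof of Theorem~\ref{thm:main}}{Proof of the main theorem}}

\subsection{Equidistribution for almost all polynomials}

\begin{theorem}\label{thm:polynomials}
There exists $\delta_0\in(0,1)$ with the following property. For all but $O(X^{n-\delta_0})$ of the polynomials $f\in\cF(X)$, every principally polarized abelian variety $A$ of dimension $g$ that has an endomorphism $\alpha$ with $f(\alpha)=0$ satisfies $D(\nu_A)\le X^{-\delta_0}$.
\end{theorem}

\begin{proof}
Put $\eta:=\theta\kappa$, so that $Y^{-2\theta}=X^{-2\eta}$. With $b$ as in Lemma~\ref{lem:test} and $c(\eta)$ as in Proposition~\ref{prop:discriminant}, put
\[
\delta_0:=\min\Bigl(\frac\kappa2,\ c(\eta),\ \frac\eta{2b+5}\Bigr).
\]
By Propositions~\ref{prop:split} and~\ref{prop:discriminant}, we may discard $O(X^{n-\delta_0})$ polynomials and assume that $f$ is generic, that $s(f)\ge c_1P$, and that~\eqref{eq:large} holds. Let $\mathcal S$ be the set of the remaining polynomials for which the conclusion fails. For each $f\in\mathcal S$, choose an $f$-triple whose measure $\nu_f$ satisfies $D(\nu_f)>X^{-\delta_0}$, and let $O_f$ be its Galois orbit. The sets $O_f$ are disjoint subsets of $\Gamma\backslash\cT(X)$, and Proposition~\ref{prop:size} gives $|O_f|\gg X^{g^2-\eta}$.

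Let $\varphi$ be a bounded Lipschitz function of mean zero. By Proposition~\ref{prop:invariance} and the Cauchy--Schwarz inequality,
\[
P^2X^{g^2-\eta}\Bigl(\int\varphi\,d\nu_f\Bigr)^2\ll\sum_{T\in O_f}\Psi_\varphi(T)^2.
\]
We sum over $f\in\mathcal S$ and apply Proposition~\ref{prop:moment}. Since $d-g^2=n$, this gives
\begin{equation}\label{eq:variance}
\sum_{f\in\mathcal S}\Bigl(\int\varphi\,d\nu_f\Bigr)^2\ll X^{n-\eta}\|\varphi\|^2.
\end{equation}

Now apply Lemma~\ref{lem:test} with $r:=X^{-\delta_0}/8$. For $f\in\mathcal S$, we have $D(\nu_f)>8r$. Hence $\sum_j|\int\varphi_j\,d\nu_f|>r$, and therefore $\sum_j(\int\varphi_j\,d\nu_f)^2>r^2/J$. Summing~\eqref{eq:variance} over $\varphi=\varphi_1,\ldots,\varphi_J$, we obtain
\[
|\mathcal S|\ll J^2r^{-4}X^{n-\eta}\ll X^{n-\eta+(2b+4)\delta_0}\le X^{n-\delta_0}.\qedhere
\]
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{thm:main}}{Completion of the proof}}
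\label{sec:completion}

Put $\delta:=\delta_0/2$. Every $K\in\cK(X)$ is isomorphic to $K_f$ for some $f\in\cF(X)$, and an abelian variety with complex multiplication by $\cO_K$ has an endomorphism annihilated by $f$. By Theorem~\ref{thm:polynomials}, the conclusion of Theorem~\ref{thm:main} fails for $O(X^{n-2\delta})$ fields. By Corollary~\ref{cor:number}, we have $|\cK(X)|\gg X^{n-\delta}$. The number of exceptional fields is therefore $O(X^{-\delta}|\cK(X)|)$. \qed

\medskip
As a consequence, the conjugates of a single abelian variety are dense at a scale that is a negative power of $X$.

\begin{corollary}\label{cor:density}
Let $\Omega\subset\Ag$ be compact, and let $K\in\cK(X)$ be a field for which the conclusion of Theorem~\ref{thm:main} holds. Let $A$ be a principally polarized abelian variety of dimension $g$ with complex multiplication by $\cO_K$. Then every point of $\Omega$ lies within distance $O_\Omega(X^{-\delta/(n+1)})$ of a Galois conjugate of $A$.
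\end{corollary}

\begin{proof}
Suppose that the ball of radius $r\le1$ around $z_0\in\Omega$ contains no conjugate of $A$. The function $\varphi(z):=\max(0,r-\dist(z,z_0))$ satisfies $\|\varphi\|\le2$, $\int\varphi\,d\nu_A=0$, and $\int\varphi\,d\mu\gg_\Omega r^{n+1}$. Hence $r^{n+1}\ll_\Omega D(\nu_A)\le X^{-\delta}$.
\end{proof}

\end{document}
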